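\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\GK}{\operatorname{GK-dim}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\B}{\mathscr B}
\newcommand{\D}{\mathcal D}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fs}{\mathfrak s}
\newcommand{\G}{\mathfrak G}
\newcommand{\X}{\mathfrak X}
\newcommand{\N}{\mathbb N}
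\newcommand{\Z}{\mathbb Z}
\newcommand{\tq}{\widetilde q}
\newcommand{\cp}[2]{\langle #1,#2^\vee\rangle}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1.}}

\title{Nichols Algebras of Pale Braidings of Arbitrary Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, in characteristic zero, all finite-dimensional Yetter--Drinfeld modules over abelian groups whose Nichols algebras have finite GK-dimension. Beyond diagonal type, the answer consists of eight exceptional cases and of families governed by Lie superalgebras. This extends to every rank the classification of pale braidings of rank 4, to which it adds three omitted families. It also corrects the classification of sums of blocks and points.
\end{abstract}

\section{Introduction}

\subsection{The context}
Throughout, $\Bbbk$ is an algebraically closed field of characteristic zero and $\Gamma$ is an abelian group. A basic step in the study of pointed Hopf algebras of finite Gelfand--Kirillov dimension is the following question, posed in \cite{AAH}: for which finite-dimensional $V\in{}^{\Bbbk\Gamma}_{\Bbbk\Gamma}\mathcal{YD}$ is $\GK\B(V)$ finite? It has been studied in three classes.
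\begin{itemize}
\item[$(a)$] \emph{Diagonal type.} Angiono and Garc\'ia Iglesias \cite{AG} proved that finite GK-dimension means finite root system, so the answer is Heckenberger's list \cite{H}.
\item[$(b)$] \emph{Sums of blocks and points.} These are the subject of the memoir of Andruskiewitsch, Angiono and Heckenberger \cite{AAH}.
\item[$(c)$] \emph{Pale braidings}, that is, all the others. Dimension 3 is treated in \cite{AAH}, and dimension 4 by Andruskiewitsch, Angiono and Moya Giusti \cite[Theorem 1.5]{AAM}, who leave the general case open. We know of no later classification in characteristic zero; see \cite{BO} for examples in characteristic 2.
\end{itemize}
We answer the question with no restriction on $V$.

\subsection{The main theorem}
Write $V=\bigoplus_{i\in I}V_i$, where $V_i$ is a submodule, homogeneous of degree $g_i$, on which $g_j$ acts by $q_{ji}\exp N_j$. Here $q_{ji}\in\Bbbk^\times$ and the $N_j$ are commuting nilpotent operators on $V$. We call such a collection a \emph{datum}; every datum can be realized over $\Z^I$. Unless stated otherwise, each $V_i$ is indecomposable under the $N_j$. Put $\tq_{ij}=q_{ij}q_{ji}$ for $i\ne j$. Let $Q=\bigoplus_i\Z\alpha_i$, and put $N_\kappa=\sum\kappa_jN_j$ for $\kappa=\sum\kappa_j\alpha_j$. We use the following terms.
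\begin{itemize}
\item The vertex $j$ \emph{acts on} $i$ if $N_jV_i\neq0$. Two vertices $i\ne j$ are \emph{linked} if $\tq_{ij}\ne1$ or one acts on the other. Connectedness refers to this relation.
\item A vertex $i$ is a \emph{point} if $\dim V_i=1$, and is \emph{thick} otherwise. A thick vertex is a \emph{block} if it acts on itself, and is \emph{pale} otherwise. A point $j$ is \emph{active} if $N_jN_k\neq0$ for some $k$, and is \emph{passive} otherwise.
\item A vertex $i$ is \emph{classical} if $q_{ii}=\pm1$ and $\tq_{ij}=1$ for all $j\neq i$. It is even if $q_{ii}=1$ and odd if $q_{ii}=-1$. A datum is \emph{weak} if all its vertices are classical.
\item If $\dim V_i=2$, write $N_j|_{V_i}=a_{ij}\epsilon_i$ with $\epsilon_i\neq0$ fixed. If $i$ is also a block, put $\cp{\alpha_j}{\alpha_i}=2a_{ij}/a_{ii}$. A \emph{Jordan block} is an even block of dimension 2.
\item A \emph{cell} is a strongly connected component of the directed graph formed by the thick vertices and the relation ``acts on''. A \emph{Lie cell} is one that consists of Jordan blocks.
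\end{itemize}
A square matrix $A\neq(0)$, with parities attached to its indices, is of \emph{finite type} if the directed graph of its non-zero entries is strongly connected and the contragredient Lie superalgebra $\g(A)$ is finite-dimensional. These are the Cartan matrices of the simple Lie algebras and of the basic classical Lie superalgebras, and they are symmetrizable; see \cite[Theorem 3]{K} and \cite{HoS}.

\begin{Definition}\label{def:adm}
A weak datum is \emph{admissible} if no vertex of a cell acts on another cell, each active point acts on only one cell, and each cell $C$ has one of the types below. Here $l$ runs over the points, and $P$ is the space of a pale vertex with simple root $\delta$.
\begin{itemize}
\item[(S)] All vertices of $C$ have dimension 2, and some vertex is odd. The matrix $A=(a_{ij})_{i,j\in C}$ is of finite type. For every $l$, the simple $\g(A)$-module of lowest weight $(a_{il})_{i\in C}$ is finite-dimensional.
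\item[(P)] $C$ is a single pale vertex, and $\rk N_j|_P=2$ for every active point $j$ acting on it. Join two such points when $N_jN_k\ne0$. On each connected component of the resulting graph, $N_jN_k=b_{jk}E$ for a single operator $E$ of rank one. The matrix $(b_{jk})$, with parities opposite to those of the points, is of finite type.
\item[(K)] $C$ consists of Jordan blocks and one pale vertex, with $\dim P\ge3$. There is an operator $u$ of rank one with $N_k|_P\in\Bbbk u$ for all $k\in C$. The matrix $A$ of $C$, formed using $u$ as $\epsilon$ on $P$, is the distinguished Cartan matrix of $\mathfrak{sl}(m|n)$ or $\mathfrak{osp}(2|2n)$. All products $N_jN_k$ vanish on $P$. For every $l$ we have $N_l(\ker u)\subset\im u$, and $\cp{\alpha_l}{\alpha_i}\in-\N_0$ for the blocks $i\in C$.
\item[(Q)] $C$ consists of a pale vertex and a Jordan block $b$, with $\cp{\delta}{\alpha_b}=-1$. On $P=\Bbbk^2\otimes\Bbbk[u]/(u^2)$ we have $N_b=u$ and $N_l=M_l\otimes u$. The numbers $m_l=-\cp{\alpha_l}{\alpha_b}$ and $-\tr M_l-\rk M_l-m_l$ belong to $\N_0$.
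\item[(H)] $C$ consists of a pale vertex and a Jordan block $b$, with $\cp{\delta}{\alpha_b}=-1$. Exactly one point $l$ acts on $C$; it is odd and does not act on $b$. On $P=\Bbbk[u,v]/(u^2,v^2)$ we have $N_b=u$ and $N_l=v-u$.
\end{itemize}
\end{Definition}

\begin{Definition}\label{def:hat}
Let $I_0$ be the union of the Lie cells. We say that $V$ is \emph{integrable} if each Lie cell has a matrix of finite type and acts on no vertex outside itself, and $\cp{\alpha_j}{\alpha_i}\in-\N_0$ for $i\in I_0$, $j\notin I_0$. In that case let $\fs$ be the semisimple Lie algebra defined by $I_0$. Let $d_j$ be the dimension of the simple $\fs$-module of lowest weight $(\cp{\alpha_j}{\alpha_i})_{i\in I_0}$, and put $\widehat V=\bigoplus_{j\notin I_0}V_j^{\oplus d_j}$.
\end{Definition}

Finally, $V$ is \emph{exceptional} if it has a vertex $i$ of dimension 2, a point $x$, and at most one further vertex $k$, which is a point, such that
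\[
q_{ii}=q_{xx}=\tq_{ix}=-1,\qquad \tq_{ik}=1,\qquad \tq_{xk}=q_{kk},
\]
and the remaining parameters are as in Table \ref{tab}, up to rescaling $\epsilon_i$.

\begin{table}[ht]
\centering
\caption{The exceptional data.}\label{tab}
\smallskip
\begin{tabular}{c|c|c|c}
\hline
Name & $(a_{ii},a_{ix},a_{ik})$ & $q_{kk}$ & Source\\ \hline
$\mathfrak E_\star$ & $(0,1)$ & & \cite{AAH}\\
$\mathfrak C_1$ & $(1,-1)$ & & \cite{AAH}\\ \hline
$\mathfrak E_{\star,\infty}$ & $(0,0,1)$ & $1$ & \cite{AAM}\\
$\X_1$ & $(0,0,1)$ & $-1$ & new\\
$\X_2$ & $(0,-1,1)$ & $1$ & new\\
$\X_3$ & $(0,-1,1)$ & $-1$ & new\\
$\X_4$ & $(1,-1,-1)$ & $1$ & new\\
$\mathfrak C_2$ & $(1,-1,0)$ & $-1$ & \cite{AAH}\\ \hline
\end{tabular}
\end{table}

\begin{Theorem}\label{main}
Let $V$ be connected. Then $\GK\B(V)<\infty$ if and only if $V$ is exceptional or the following three conditions hold:
\begin{itemize}
\item[$(i)$] every thick vertex is classical;
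\item[$(ii)$] $V$ is integrable;
\item[$(iii)$] every connected component of $\widehat V$ is admissible, or is of diagonal type with finite root system.
\end{itemize}
When these conditions hold, $\GK\B(V)=\dim\fs-\rk\fs+\GK\B(\widehat V)$.
\end{Theorem}

The conditions can be checked using Heckenberger's list, Kac's list, and the known criterion for a highest weight module to be finite-dimensional (\cite[Theorem 8]{K} together with odd reflections). The Hilbert series of an admissible datum is given by Theorem \ref{lin}. We do not give defining relations, and for exceptional $V$ we only prove the bound $\GK\B(V)\le6$.

Type (P) attaches a pale braiding to every matrix of finite type. The algebras $\mathfrak E_{3,-}$ and $\mathfrak E_{3,+}$ of \cite{AAM} correspond to $\mathfrak{sl}_2$ and $\mathfrak{osp}(1|2)$. Type (H) is an isolated example of rank 7, which comes from the Hamiltonian Lie superalgebra in six odd variables.

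\begin{Remark}\label{rem:corr}
Theorem \ref{main} disagrees with two published statements.

$(a)$ For pale braidings of rank 4 it gives the list of \cite[Theorem 1.5]{AAM} together with $\X_1$, $\X_2$, $\X_3$. These are discarded in \cite[Lemma 5.4 and Proposition 5.6]{AAM}. The proof of that lemma deduces $a_1=0$ from a term $a_1x_{12}$, although $x_{12}=0$ there. The proposition relies on \cite[Lemma 5.4.11]{AAH}, which would exclude $\X_4$. Our proof that these four algebras have finite GK-dimension, in Section \ref{ss:exc}, is independent of Sections 3--6.

$(b)$ The main theorem of \cite{AAH} allows no link between two blocks. Here is a direct counterexample. Let $(b_{ij})$ be the symmetrized Cartan matrix of a simple Lie algebra $\fs$, and let $g_j$ act on $V_i=\Bbbk^2$ by $\left(\begin{smallmatrix}r&1\\0&r^{-1}\end{smallmatrix}\right)^{b_{ij}}$. If $r$ is not a root of unity, the braiding is diagonal, and its diagram consists of two disjoint copies of the Dynkin diagram of $\fs$. At $r=1$ we get linked Jordan blocks. By semicontinuity, their Nichols algebra has GK-dimension at most $\dim\fs-\rk\fs$.

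For this reason we take from \cite{AAH} only Theorem \ref{small} and a general lemma on filtrations.
\end{Remark}

In Section 3 we attach a Lie superalgebra to a weak datum and show that it determines the Hilbert series. Sections 4 and 5 decide when it is finite-dimensional, and Sections 6 and 7 finish the proof. Section 3 follows the idea used by Etingof and Kazhdan for Kac--Moody algebras \cite{EK}; quantization with a nilpotent Casimir element appears in \cite{EG}. The role of $\mathfrak{sl}_2$ for the Jordan plane is known \cite{ADP}, and the passage from $V$ to $\widehat V$ extends the computation in \cite{AAH} for one Jordan block. Obtaining Jordanian objects as singular limits is a classical device, see, e.g., \cite{ACC}.

\section{Preliminaries}

\subsection{Conventions}
For $J\subset I$ we write $V_J=\bigoplus_{j\in J}V_j$. The scalars $q_{ij}$ extend to a bicharacter $q$ on $Q$. Let $H_V$ be the $Q$-graded Hilbert series of $\B(V)$. It is the product of the series of the connected components, and it can only decrease on passing to a subquotient of $V$. Its coefficients are ranks of quantum symmetrizers, so they are lower semicontinuous in algebraic families.

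Let $\tau$ be the flip and $p_j$ the projection onto $V_j$. The braiding is $\tau R$, with $R=q\exp(\sum_jp_j\otimes N_j)$. Let $F$ be an invertible operator on $V\otimes V$ that is a polynomial in the $p_j$ and $N_j$ of the two factors. Then $\prod_{a<b}F_{ab}$ intertwines the braid group actions defined by $\tau R$ and $\tau RFF_{21}^{-1}$. We call this \emph{twisting}. It shows that $H_V$ depends on the $q_{ij}$ only through the $q_{ii}$ and the $\tq_{ij}$. It also allows us to replace $\sum p_j\otimes N_j$ by $t/2$, where
\[
t=\textstyle\sum_j(p_j\otimes N_j+N_j\otimes p_j).
\]

\subsection{Known results}
\begin{Theorem}[\cite{AG,H}]\label{diag}
A Nichols algebra of diagonal type has finite GK-dimension if and only if its root system is finite. Its Dynkin diagram then has the following properties.
\begin{itemize}
\item[\rm(D1)] A vertex labelled $1$ is isolated.
\item[\rm(D2)] In a triangle, the product of the edge labels is $1$ and some vertex is labelled $-1$.
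\item[\rm(D3)] There is no induced square, and no vertex has four pairwise non-adjacent neighbours.
\item[\rm(D4)] If a vertex labelled $s$ is joined to three pairwise non-adjacent vertices labelled $-1$, by edges labelled $r$, $r$, $r^{\pm1}$, then $s=r=-1$.
\end{itemize}
\end{Theorem}
These properties are read from \cite{H}. For (D4), a reflection at one end reduces us to three equal edges. The lemma of \cite{H} on forks of rank 4 then gives $sr=1$, and after reflecting at the three ends it gives $-sr^2=1$.

The next statement collects \cite[Theorems 1.2.2, 4.1.1, 8.1.3 and Lemma 8.1.1]{AAH}. To apply the results in dimension 3, restrict to a plane in $V_i$ and a line in $V_j$.

\begin{Theorem}\label{small}
Assume that $\GK\B(V)<\infty$, and let $j\ne i$.
\begin{itemize}
\item[$(a)$] If $i$ is a block, then $\dim V_i=2$ and $q_{ii}=\pm1$. If $\tq_{ij}\neq1$, then $q_{ii}=q_{jj}=\tq_{ij}=-1$ and $\cp{\alpha_j}{\alpha_i}=-2$. If $\tq_{ij}=1$ and $j$ acts on $i$, then $\cp{\alpha_j}{\alpha_i}\in-\N$, and $q_{jj}=\pm1$ when $i$ is odd.
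\item[$(b)$] If $i$ is pale, then $q_{ii}=-1$. If $j$ acts on $i$, then either $\tq_{ij}=1$ and $q_{jj}=\pm1$, or $\tq_{ij}=q_{jj}=-1$.
\end{itemize}
\end{Theorem}

\subsection{The splitting technique}
If $I=J\sqcup J'$, then $\B(V)\simeq\B(K)\#\B(V_J)$, where $K=\ad_c\B(V_J)(V_{J'})$ is a Yetter--Drinfeld module over $\B(V_J)\#\Bbbk\Gamma$ \cite[Proposition 8.6]{HS1}.

\begin{Lemma}\label{refl}
Let $x$ be a point with $q_{xx}=-1$ that acts on no vertex $j$ with $\tq_{xj}=1$. Put $\alpha_x'=-\alpha_x$. For $j\ne x$, put $\alpha'_j=\alpha_j+\alpha_x$ if $\tq_{xj}\ne1$, and $\alpha'_j=\alpha_j$ otherwise. Let $R_xV$ be the datum with the same spaces, scalars $q(\alpha'_j,\alpha'_k)$ and operators $N_{\alpha'_j}$. Then $\GK\B(V)$ is finite if and only if $\GK\B(R_xV)$ is finite.
\end{Lemma}
\begin{proof}
Split off $V_x$, so that $K=\bigoplus_jK_j$ with $K_j=V_j\oplus[V_x,V_j]_c$. If $\tq_{xj}=1$, the second summand is zero. Otherwise $1-\tq_{xj}\exp N_x$ is invertible, so the action and the coaction of $\Lambda(V_x)$ give isomorphisms between the two summands.

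The braided monoidal isomorphism $\Omega$ of \cite[Section 12.3]{HS2} exchanges action and coaction, and it preserves underlying spaces and Nichols algebras. In the second case $\Omega(K_j)$ is freely generated over $\Lambda(V_x^*)$ by the coinvariant subspace $[V_x,V_j]_c$. Hence $\Omega(K)$ is the module obtained by splitting off $V_x^*$ from $R_xV$. So the two Hilbert series agree, up to a linear change of degrees and a polynomial factor.
\end{proof}

\section{Weak data and Lie superalgebras}
In this section the $V_i$ need not be indecomposable.

\subsection{The Lie superalgebra of a weak datum}
Let $\G$ be a Lie superalgebra with an even non-degenerate invariant supersymmetric form. We call $\G$ \emph{split} if it has an even abelian subalgebra $\ft\oplus\ft^*$, with isotropic summands, such that:
\begin{itemize}
\item $\ft$ acts diagonalizably, with zero weight space $\ft\oplus\ft^*$;
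\item each root space is finite-dimensional, is purely even or purely odd, and is acted on nilpotently by $\ft^*$.
\end{itemize}
The form identifies $\ft^*$ with the dual of $\ft$. Write $N_\kappa=\ad\kappa$ for $\kappa\in\ft^*$. By invariance, for $x\in\G_\alpha$ and $f\in\G_{-\alpha}$,
\begin{equation}\label{br}
[x,f]=(x,f)\alpha+h,\qquad\text{where } h\in\ft\ \text{ and }\ \kappa(h)=(N_\kappa x,f).
\end{equation}

Let $V$ be weak. Put $\ft^*=\Bbbk\otimes Q$, let $(p_j)$ be the basis of $\ft$ dual to $(\alpha_j)$, and put $\h=\ft\oplus\ft^*$. Let $p_j$ act on $V$ as the projection and $\alpha_j$ as $N_j$. Formula \eqref{br} makes $V^*\oplus\h\oplus V$ a local Lie superalgebra with an invariant form. Let
\[
\g=\g(V)=\n_-\oplus\h\oplus\n
\]
be the minimal graded Lie superalgebra with this local part \cite[Section 1.2]{K}. It is $Q$-graded and split, and $\n=\n(V)$ is generated by $V$. Let $\Delta$ be its set of roots. We say that $\kappa$ \emph{acts on} a root $\alpha$ if $N_\kappa\g_\alpha\ne0$.

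\begin{Lemma}\label{basic}
Let $\G$ be split.
\begin{itemize}
\item[$(a)$] Let $\beta_1,\dots,\beta_r$ be linearly independent roots, no difference of which is a root. Let $V'$ be the weak datum with spaces $\G_{\beta_a}$ and operators $N_{\beta_a}$. Then $\n(V')$ is the quotient of the subalgebra generated by the $\G_{\beta_a}$ by the radical of its pairing with the subalgebra generated by the $\G_{-\beta_a}$.
\item[$(b)$] Let $\alpha\neq\kappa$ be roots whose difference is not a root, and let $T=N_\kappa\otimes1+1\otimes N_\alpha$ on $\G_\alpha\otimes\G_\kappa$. Then $\im T$ is a quotient of the $\ft^*$-module $[\G_\alpha,\G_\kappa]$. If $\alpha$ acts on $\kappa$, then $\rk T\ge\dim\G_\alpha$. If moreover $\kappa$ acts on $\alpha$ and $N_\alpha\G_\alpha=0$, then $N_\alpha\im T\ne0$.
\item[$(c)$] Let $\G=\g(V)$, let $\delta$ be an odd simple root with space $P$ and $N_\delta P=0$, and let $\alpha_j\ne\delta$. Then $\g_{\alpha_j+d\delta}$ is isomorphic to the image of $\prod_{a=1}^d(N_j^{(a)}\otimes1+1\otimes N_\delta)$ on $\Lambda^dP\otimes V_j$. For a point $j$ this is $\Lambda^d(N_jP)$.
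\end{itemize}
\end{Lemma}
\begin{proof}
$(a)$ The pairing is computed recursively from \eqref{br}, so it depends only on $V'$. In $\g(V')$ it is non-degenerate.

$(b)$ For $f\in\G_{-\alpha}$ we have $[f,[x,y]]=\pm\big((N_\kappa x,f)y+(x,f)N_\alpha y\big)$. So $[x,y]\mapsto T(x\otimes y)$ is well defined. For the other claims, take $y$ with $N_\alpha y\neq0=N_\alpha^2y$ and evaluate on $\G_\alpha\otimes y$.

$(c)$ Here $[P,P]=0$, and $[P,P^*]$ commutes with $P$ and $P^*$. So the pairing of $\ad x_1\cdots\ad x_d(y)$ with $\ad f_1\cdots\ad f_d(f)$ is $\pm(\det([x_a,f_b])y,f)$. Now use \eqref{br}.
\end{proof}

\begin{Example}\label{takiff}
Suppose that all $V_i$ have dimension 2 and that $A=(a_{ij})$ is symmetrizable. The algebra $\g(A)\otimes\Bbbk[\epsilon]/(\epsilon^2)$, with the form given by the coefficient of $\epsilon$, is split, and its simple root spaces form the datum $V$. Hence $\n(V)=\n(A)\otimes\Bbbk[\epsilon]/(\epsilon^2)$.
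\end{Example}

\subsection{The Hilbert series}
\begin{Theorem}\label{lin}
If $V$ is weak, then $\B(V)$ and $U(\n)$ have the same $Q$-graded Hilbert series. Hence $\GK\B(V)<\infty$ if and only if $\dim\n<\infty$, and in that case $\GK\B(V)=\dim\n_{\bar0}$.
\end{Theorem}
\begin{proof}
Let $\mathcal C$ be the category of $Q$-graded $\h$-supermodules on which $\ft$ acts through the grading, with the infinitesimal braiding $t$. The transpose $\varpi$ of the bracket of $\n_-$ makes $\n$ a Lie bialgebra in $\mathcal C$. This means that $\varpi[x,y]$ is the sum of the usual cocycle terms and a fixed multiple of $t(x\wedge y)$. The map $\varpi$ is injective in degrees $\ge2$, because $V^*$ generates $\n_-$.

We use \v Severa's quantization \cite[Theorem 1, Proposition 2, and the remark on infinitesimally braided Lie bialgebras in Section 5]{S}. It gives a Hopf algebra structure $(\sum\hbar^km_k,\sum\hbar^k\Delta_k)$ on the object $U(\n)$, for the super flip multiplied by $e^{\hbar t/2}$. The associator is trivial, because $t_{12}$ and $t_{23}$ commute. The pair $(m_0,\Delta_0)$ is the usual structure, and $\Delta_1-\Delta_1^{\rm op}=\varpi$ on $\n$, as computed in the proof of \cite[Theorem 2]{S}. The structure maps are obtained, by composition and inversion, from the usual Hopf structure of $U(\n)$ and from power series in $\hbar\widetilde t$. Here $\widetilde t$ is the infinitesimal braiding on $U(\n)\otimes U(\n)$ in the category of dimodules; each of its terms contains exactly one occurrence of $\varpi$ or $t$.

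\step1 \emph{Specialization at $\hbar=1$.} Call a decreasing graded filtration $F$ of $\n$ \emph{good} if it is finite in each degree, the bracket preserves it, and $\varpi$ and the $N_j$ raise it by one. For the induced filtration on $U(\n)$, the maps $m_k$ and $\Delta_k$ raise the filtration by $k$. So, if a good filtration exists, the series are polynomials in each degree. Setting $\hbar=1$ then gives a connected graded braided Hopf algebra $R$ with $R^1=V$. It does not depend on $F$, and $\gr_FR=U(\gr_F\n)$.

Filter $V$ by the powers of the ideal generated by the $N_j$. We extend this filtration to $\n$ in two ways. Let $F'$ be generated by brackets. Define $F''$ recursively in degrees $\geq 2$ by $F''^a=\varpi^{-1}F''^{a+1}(\n\otimes\n)$. Since $t$ raises the filtration by one, the formula for $\varpi[x,y]$ and induction on the degree show that $\varpi$ raises $F'$ by one and that the bracket preserves $F''$. Thus both filtrations are good.

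\step2 \emph{$R$ is a Nichols algebra.} The Lie superalgebra $\gr_{F'}\n$ is generated in degree one, hence so is $R$.

Let $y\ne0$ be a homogeneous primitive element of degree $\geq2$, with $y\in F''^a\setminus F''^{a+1}$. Its class in $U(\gr\n)$ is primitive, so $y=y_0+y_1$ with $y_0\in F''^a\n$ and $y_1\in F''^{a+1}R$. Antisymmetrize the equation $\Delta y=y\otimes1+1\otimes y$. Since $\Delta_0$ is cocommutative, we get $\varpi(y_0)\in F''^{a+2}$. Hence $y_0\in F''^{a+1}$, a contradiction.

So $R$ is the Nichols algebra of a twist of $V$, and the first claim follows. If $\dim\n=\infty$, then $\n$ is non-zero in every degree, and $U(\n)$ has superpolynomial growth.
\end{proof}

\begin{Lemma}\label{ext}
Assume that $\GK\B(V)<\infty$ and that $V_J$ is weak. Let $\D(J)$ be the datum of diagonal type with $\dim\n(V_J)_\alpha$ points of degree $\alpha$ for each $\alpha$, and $\dim V_k$ points of degree $\alpha_k$ for each $k\notin J$, braided by the bicharacter $q$. Then $\D(J)$ has a finite root system.
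\end{Lemma}
\begin{proof}
The filtration of $V$ used above induces one on $\B(V)$. The algebra $\gr\B(V)$ is a braided Hopf algebra with diagonal braiding $q$, generated by $\gr V$ \cite[Lemma 3.4.2]{AAH}. After twisting, $\gr\B(V_J)$ is a Hopf superalgebra generated by primitive elements, so it is an enveloping algebra $U(\n')$. By Theorem \ref{lin}, $\n'$ and $\n(V_J)$ have the same graded dimension. Thus $\D(J)$ is a space of primitive elements of $\gr\B(V)$. Its Nichols algebra therefore has finite GK-dimension, and Theorem \ref{diag} applies.
\end{proof}

The vertices of $\D(J)$ that come from $\n(V_J)$ are labelled $\pm1$ and are pairwise non-adjacent.

\subsection{Splitting off classical vertices}
Let $V$ be weak and $J\subset I$. A \emph{representation of $V_J$} is a $Q$-graded superspace with operators from $V_J^*\oplus\h\oplus V_J$ that respect the local brackets, $\ft$ acting through the grading. For a point $l\notin J$ put
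\[
L_l^J=\bigoplus_{\nu\in\N_0^J}\g_{\alpha_l+\nu}.
\]
Since the form is non-degenerate, $L_l^J$ is the unique simple representation generated by a vector $v_l$ of degree $\alpha_l$ killed by $V_J^*$ and $\ft^*$. We call it \emph{neutral} if $\ft^*L_l^J=0$.

\begin{Lemma}\label{neutral}
$(a)$ If all products $N_jN_k$ vanish on $V_J$, then $L_l^J$ is neutral.

$(b)$ If $I\setminus J$ consists of points and all the $L^J_l$ are neutral, then $\n=\n(V_J)\oplus\bigoplus_lL_l^J$.
\end{Lemma}
\begin{proof}
$(a)$ Let $S=\sum_kN_kV_J$. By \eqref{br}, $[S,V_J^*]\subset\ft^*$. So in the universal representation $T(V_J)v_l$, the subspace $T(V_J)\,S\,T(V_J)v_l$ is a proper subrepresentation. It contains the image of $\ft^*$.

$(b)$ Grade $\g$ by the total degree in $I\setminus J$, so that $\g^{(1)}=\bigoplus L_l^J$. Let $f_l$ span $V_l^*$. It commutes with $V_J$, so $[f_l,\g^{(1)}]$ lies in the ideal of $\g^{(0)}$ generated by $[v_l,f_l]\in\Bbbk\alpha_l$. This ideal kills $\g^{(1)}$. Hence $f_l$ kills $\g^{(2)}=[\g^{(1)},\g^{(1)}]$. An element of $\g^{(2)}$ of least height is then killed by all of $V^*$, so $\g^{(2)}=0$.
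\end{proof}

In the next result $V$ need not be weak.

\begin{Proposition}\label{split}
Let $I=J\sqcup J'$, where the vertices of $J$ are classical and act on no vertex of $J'$. Let $V^0$ be the weak datum obtained by replacing each $V_l$, $l\in J'$, by an even point with the same operator on $V_J$. Assume that the modules $L_l=L_l^J$ of $V^0$ are neutral. Then $H_V=H_{V_J}H_{V'}$, where $V'=\bigoplus_{l\in J'}L_l\otimes V_l$ is graded by the weights of the $L_l$, and its braiding is the super flip tensored with the braiding $c$ of $V_{J'}$.
\end{Proposition}
\begin{proof}
By twisting, assume that $q_{jl}=q_{lj}=1$ for $j\in J$, $l\in J'$. In $V^0$ take $q_{lm}=1$ for all $l,m\in J'$. Split off $V_J$ from $V$ and from $V^0$, obtaining $K=\bigoplus K_l$ and $K^0=\bigoplus K_l^0$. Let $\sigma$ be the braiding of $K^0$. The $g_j$ with $j\in J$ act trivially on $V_{J'}$. Hence $K_l=K_l^0\otimes V_l$, and the braiding of $K$ is $\sigma\otimes c$.

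Replacing all the $q_{lm}$, $l,m\in J'$, by $-1$ gives another weak datum and changes $\sigma$ into $-\sigma$. By Theorem \ref{lin} and Lemma \ref{neutral}$(b)$, the Nichols algebras of $\sigma$ and $-\sigma$ have the Hilbert series of the symmetric and the exterior superalgebra of $L=\bigoplus L_l$. So in each degree the ranks of $1+\sigma$ and $1-\sigma$ add up to the dimension of $K^0\otimes K^0$. Therefore $\sigma^2=1$.

Let $\pi_k$ be the graded trace of a $k$-cycle acting on $(K_l^0)^{\otimes k}$ through $\sigma$. The Hilbert series of $\B(K_l^0)$ is $\exp(\sum\pi_k/k)$, so $\pi_k$ is the same as for the super flip on $L_l$. These traces determine the graded character of $\prod_lS_{n_l}$ on $\bigotimes_l(K^0_l)^{\otimes n_l}$. Hence there is a graded $S_n$-isomorphism $(K^0)^{\otimes n}\to L^{\otimes n}$ preserving the summands indexed by $(l_1,\dots,l_n)$. Tensor it with the identities of the spaces $V_{l_1}\otimes\dots\otimes V_{l_n}$. The resulting map intertwines the quantum symmetrizers of $K$ and $V'$.
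\end{proof}

\section{Necessary conditions for weak data}
In this section $V$ is weak and $\dim\g<\infty$. We prove:

\begin{Theorem}\label{nec}
If $V$ has no Lie cell, then it is admissible.
\end{Theorem}

\subsection{Real roots}
A root $\alpha$ is \emph{thick} if some $N_j$ acts on $\g_\alpha$ non-trivially, and it is \emph{real} if $N_\alpha$ does.

\begin{Lemma}\label{real}
$(a)$ An even thick root is real.

$(b)$ If $\alpha$ is real, then $\dim\g_\alpha=2$, and $N_\kappa=\frac12\cp\kappa\alpha N_\alpha$ on $\g_\alpha$ for all $\kappa\in Q$. Here $\cp\kappa\alpha$ is an integer, which is even if $\alpha$ is odd.

$(c)$ If $\alpha$ is real, $\kappa\in\Delta$ and $\kappa-\alpha\notin\Delta\cup\{0\}$, then $\cp\kappa\alpha\le0$. If equality holds, then $\alpha$ does not act on $\kappa$.

$(d)$ The reflections $s_\alpha$ in the real roots are induced by isometric automorphisms of $\g$ preserving $\ft$ and $\ft^*$. There is a Euclidean product on $\mathbb R\otimes Q$ such that $\cp\kappa\alpha=2(\kappa|\alpha)/(\alpha|\alpha)$.
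\end{Lemma}
\begin{proof}
$(a)$ Choose $x\in\g_\alpha$, $f\in\g_{-\alpha}$ and $j$ with $(x,f)=0$ and $(N_jx,f)=1$. Suppose that $\alpha$ is even and not real. By \eqref{br}, the commutator $[x,f]$ acts as the identity on $\bigoplus_{k\in\Z}\g_{\alpha_j+k\alpha}$. This contradicts the vanishing of its trace.

$(b)$ Fix $x$ with $N_\alpha x\ne0$. Take any $f$ with $(x,f)=0$ and $(N_\alpha x,f)=1$. Then $h=[x,f]\in\ft$ and $\alpha(h)=1$, so $x$ and $f$ generate $\mathfrak{sl}_2$ or $\mathfrak{osp}(1|2)$. Hence $\alpha_j(h)=(N_jx,f)$ lies in $\frac12\Z$, and in $\Z$ if $\alpha$ is odd. This affine function of $f$ must be constant, so $N_jx\in\langle x,N_\alpha x\rangle$. The representation theory of the two algebras gives $\g_\alpha=[x,\h]=\langle x,N_\alpha x\rangle$. Put $\alpha^\vee=2h$.

$(c)$ The space $\g_\kappa$ consists of lowest weight vectors, which gives the inequality. If their weight is zero, then $x$ kills them, so $[\g_\alpha,\g_\kappa]=0$. Now apply Lemma \ref{basic}$(b)$.

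$(d)$ Use the standard lift of the reflection to $SL_2$. It preserves $\ft$ and $\h$, hence also the set $\ft^*$ of ad-nilpotent elements of $\h$. The reflections permute the finite spanning set $\Delta$, so they generate a finite group.
\end{proof}

\begin{Lemma}\label{oneway}
Let $C$ be a cell and $\rho$ a thick positive root with support disjoint from $C$. If $\rho$ acts on some vertex of $C$ and no vertex of $C$ acts on $\rho$, then $C$ is a Lie cell.
\end{Lemma}
\begin{proof}
Otherwise choose a shortest path $i_0,\dots,i_r$ in $C$ such that $\rho$ acts on $i_0$, each vertex acts on the next, and $i=i_r$ is odd. The other vertices of the path are Jordan blocks. Replace $\rho$ by $s_{i_{r-1}}\cdots s_{i_0}\rho$. By Lemma \ref{real}$(c)$ and $(d)$, the new $\rho$ is thick and acts on $i$, no vertex of $C$ acts on it, and $\rho-\alpha_i\notin\Delta$.

By Lemma \ref{real}$(c)$, $\rho$ is not real, hence it is odd. The even root space $\g_{\rho+\alpha_i}$ has the subquotient $\g_\rho\otimes N_\rho V_i$, on which $\ft^*$ acts non-trivially. So $\rho+\alpha_i$ is real and its root space has dimension 2. Then $N_\rho V_i$ is a line and $N_{\rho+\alpha_i}$ kills both tensor factors, a contradiction.
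\end{proof}

\begin{Lemma}\label{big}
Let $\delta$ and $\kappa$ be roots acting on each other, with $\dim\g_\delta\ge3$ and $\kappa-\delta\notin\Delta\cup\{0\}$. Then $\kappa$ is even and real, $\cp\delta\kappa=-1$, and $N_\kappa^2\g_\delta=0$.
\end{Lemma}
\begin{proof}
By Lemma \ref{basic}$(b)$, both $\delta$ and $\delta+\kappa$ are thick of multiplicity $\ge3$. So they are odd and not real. Thus $\kappa$ is even, hence real. Let $u$ and $\epsilon$ denote $N_\kappa$ on $\g_\delta$ and on $\g_\kappa$, and put $a=\frac12\cp\delta\kappa$. Since $N_{\delta+\kappa}$ kills $\im T$,
\[
0=(u+(a+1)\epsilon)(u+a\epsilon)=u^2+(2a+1)u\epsilon .\qedhere
\]
\end{proof}

\begin{Lemma}\label{rank2}
Let $P$ be the space of a pale vertex and let $j$ be a point. If $N_kN_jP\ne0$ for some $k$, then $\dim N_jP=2$.
\end{Lemma}
\begin{proof}
The root $\alpha_j+\delta$ has space $U=N_jP$ and is thick. Suppose that $\dim U\ge3$. Then $\alpha_j+2\delta$, whose space is $\Lambda^2U$, is also thick of multiplicity $\geq 3$. One of these two roots is even, which contradicts Lemma \ref{real}.
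\end{proof}

\subsection{Proof of Theorem \ref{nec}}
By Lemma \ref{oneway}, no vertex of a cell acts on another cell. Suppose that a point $j$ satisfies $N_kN_jP\ne0$. The same lemma, applied to $\rho=\alpha_j+\delta$, shows that $j$ acts on no other cell. It remains to determine the type of a cell $C$.

\step1 \emph{The matrix of $C$.} Assume that $C$ is not a single pale vertex. For $i\in C$ choose a generic pair $(e_i,f_i)\in V_i\times V_i^*$ on the irreducible quadric $(e_i,f_i)=0$, and put $a_{ij}=(N_je_i,f_i)$. Then $a_{ij}\ne0$ exactly when $j$ acts on $i$.

By \eqref{br}, the subalgebra generated by $\ft$ and the $e_i$, $f_i$ maps onto $\g(A)$, realized with Cartan subalgebra $\ft$. So $A$ is of finite type. (This argument applies to Lie cells as well.) In particular, action is a symmetric relation within $C$. Lifting root vectors to $\g$ and using \eqref{br}, we also get:
\begin{equation}\label{orth}
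\text{non-orthogonal roots of $\g(A)$ act on each other in $\g$.}
\end{equation}
If all vertices of $C$ have dimension 2, then $C$ has type (S), since the modules attached to the points are subquotients of $\g$.

\step2 \emph{A vertex of dimension $\ge3$.} Such a vertex is pale; let $P$ be its space and $\delta$ its root. Let $b$ be a neighbour in $C$, with root $\beta$. By Lemma \ref{big}, $b$ is a Jordan block, $\cp\delta\beta=-1$, and $u=N_\beta|_P$ satisfies $u^2=0$. Write $V_b=\Bbbk[\epsilon]/(\epsilon^2)$ with $N_\beta=\epsilon$, and put $\gamma=2\delta+\beta$. By Lemma \ref{basic}$(c)$, $\g_\gamma$ is the image of
\[
\Theta=u\otimes u-\tfrac12(u\otimes1+1\otimes u)\epsilon\qquad\text{on }\Lambda^2P\otimes V_b .
\]

Suppose that $\rk u=1$. The image is $(\im u\wedge\ker u)\epsilon\simeq\ker u/\im u\neq0$, and $N_\gamma$ kills it. By Lemma \ref{real}$(a)$,
\begin{equation}\label{kcond}
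N_k(\ker u)\subset\im u\qquad\text{for all }k.
\end{equation}

Suppose that $\rk u\ge2$, and choose $x,y$ with $ux\wedge uy\ne0$. Then $\epsilon\Theta(x\wedge y)=(ux\wedge uy)\epsilon\ne0$. So $\gamma$ is thick, hence real, and $\g_\gamma$ is spanned by $\Theta(x\wedge y)$ and $(ux\wedge uy)\epsilon$. This forces $\rk u=2$. It also forces $\ker u=\im u$, because $\Theta(x\wedge z)=-\frac12(ux\wedge z)\epsilon$ for $z\in\ker u$.

Thus $P$ is free of rank 2 over $R=\Bbbk[u]/(u^2)$. The $R$-trace of $N_\kappa$ has the form $\tau_\kappa u$, and
\[
N_\kappa\Theta(x\wedge y)=\tfrac12\big(\cp\kappa\beta-\tau_\kappa\big)(ux\wedge uy)\epsilon .
\]
Since $\tau_\gamma=2$ and $\cp\gamma\beta=0$, we obtain
\begin{equation}\label{gamma}
\cp\kappa\gamma=\tau_\kappa-\cp\kappa\beta .
\end{equation}
In both cases $2\delta+\beta$ is a root.

\step3 \emph{If $\rk u=2$ for some neighbour $b$, then $C$ has type} (Q) \emph{or} (H). For any other vertex $k$, put $m_k=-\cp{\alpha_k}\beta\in\N_0$ and $\tau_k=\tau_{\alpha_k}$. Let $r_k$ be the largest $r\le2$ with $\alpha_k+r\delta\in\Delta$. Since $\alpha_k+r_k\delta-\gamma$ is not a root, Lemma \ref{real}$(c)$ and \eqref{gamma} give
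\begin{equation}\label{ineq}
\tau_k+m_k+r_k\le0 .
\end{equation}
Suppose that a thick $k$ acts on $P$. Then $r_k=2$ by Step 2, so both $\cp{\alpha_k}\gamma$ and $\cp\gamma{\alpha_k}$ are $\le-2$. This contradicts Lemma \ref{real}$(d)$. If $k$ does not act on $P$, then \eqref{ineq} gives $m_k=0$. So $C$ has just two vertices. If $uN_l|_P=0$ for every point $l$, then \eqref{ineq} says that $C$ has type (Q).

Suppose now that $uN_l|_P\ne0$, and put $\rho=\alpha_l+\delta$. By Lemma \ref{rank2}, $\g_\rho=N_lP$ is free of rank one over $R$, so $N_l$ acts on it by $\tau_lu$. By \eqref{ineq}, $\tau_l$ is an integer $\le-2-m_l$. So $\rho$ is real and $\cp\beta\rho=2/\tau_l$. By Lemma \ref{real}$(b)$, $\tau_l=-2$, $m_l=0$ and $\rho$ is even. Thus $l$ is odd. The operator $v=N_l+u$ satisfies $v^2=0\neq uv$, so $P\simeq\Bbbk[u,v]/(u^2,v^2)$. Moreover,
\[
\cp\beta\rho=\cp\gamma\rho=\cp\rho\beta=\cp\rho\gamma=-1 .
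\]

Let $l'$ be another point, and write $N_{l'}=c_1v+c_2u+c_3uv$ on $P$. Suppose that $c_1\neq0$. Then $\rho'=\alpha_{l'}+\delta$ has the same properties as $\rho$, and $(\rho|\rho')\le0$. The non-zero vector $\beta+\gamma+\rho+\rho'$ then has a non-positive product with each of its four summands, which is impossible.

So $c_1=0$. Now $\cp{\alpha_{l'}}\rho=-c_2\le0$ and $\tau_{l'}=2c_2$. By \eqref{ineq}, $c_2=m_{l'}=r_{l'}=0$. Thus $l'$ does not act on $C$, and $C$ has type (H).

\step4 \emph{If $\rk u=1$ for every neighbour, then $C$ has type} (K). Suppose that $C$ has another odd vertex $k$. Choose a shortest path from $P$ to such a vertex, through Jordan blocks $b_1,\dots,b_r$. The root $\delta'=s_{b_r}\cdots s_{b_1}\delta$ has multiplicity $\dim P$ in $\g$. It is not orthogonal to $\alpha_k$ in $\g(A)$, and $\delta'-\alpha_k\notin\Delta$. This contradicts \eqref{orth} and Lemma \ref{big}. So all other vertices of $C$ are Jordan blocks.

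Suppose that $\delta$ has coefficient 2 in some root of $\g(A)$. A lowest such root has the form $\delta+\kappa$, with $\kappa$ an odd root. Since $\delta$ is isotropic, $\kappa$ is not orthogonal to $\delta$, and $\kappa-\delta$ is not a root of $\g(A)$. Indeed, both facts follow from $(\ad e_\delta)^2=0$ and from the equality $[\g(A)_\mu,\g(A)_\nu]=\g(A)_{\mu+\nu}$ for roots $\mu$, $\nu$, $\mu+\nu$ \cite[Proposition 2.5.5]{K}. By Example \ref{takiff}, $\kappa-\delta$ is not a root of $\g$ either, since it is supported on the Jordan blocks. Again this contradicts Lemma \ref{big}.

Hence $A$ is the distinguished matrix of $\mathfrak{sl}(m|n)$ or $\mathfrak{osp}(2|2n)$. So $P$ has at most two neighbours. If there are two, say $b$ and $b'$, then $((N_b+N_{b'})e,f)=0$ for generic $(e,f)$ on the quadric. Thus $N_{b'}=-N_b$ on $P$.

It remains to exclude $N_jN_kP\ne0$. The operator $u$ has rank one and commutes with the nilpotent $N_j$, so $uN_j=0$. Hence $j$ and $k$ would be points. The roots $\rho_j=\alpha_j+\delta$ and $\rho_k=\alpha_k+\delta$ act on each other. If one of them is real, call it $\nu$. Otherwise both are odd and $j\ne k$; then $\nu=\rho_j+\rho_k$ is real, with root space $\im T$, by Lemmas \ref{basic}$(b)$ and \ref{real}. In either case $N_\beta\g_\nu=0$, so $(\beta|\nu)=0$. But $\cp\nu\beta<0$, a contradiction.

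The remaining conditions in (K) are \eqref{kcond} and Lemma \ref{real}$(c)$.

\step5 \emph{A single pale vertex has type} (P). For an active point $j$ acting on $P$, the space $N_jP$ is a plane by Lemma \ref{rank2}. It has a unique invariant line $\ell_j$. If $N_jN_k\neq0$, this operator has image $\ell_j=\ell_k$ and kernel $N_j^{-1}\ell_j=N_k^{-1}\ell_k$. Hence $N_jN_k=b_{jk}E$ on each connected component. The roots $\alpha_j+\delta$ form a datum as in Example \ref{takiff}, with matrix $(b_{jk})$. By Lemma \ref{basic}$(a)$, this matrix is of finite type. \qed

\section{Admissible data}
In this section we prove:

\begin{Theorem}\label{suf}
If $V$ is admissible, then $\dim\n(V)<\infty$.
\end{Theorem}

For a cell $C$, let $\overline C$ be the union of $C$ and the active points acting on it. Let $J$ be the union of the sets $\overline C$, which are pairwise unlinked. It suffices to prove the following for each type:
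\begin{itemize}
\item[(1)] $\n(V_{\overline C})$ is finite-dimensional;
\item[(2)] $L_l^{\overline C}$ is neutral and finite-dimensional for every passive point $l$.
\end{itemize}
Indeed, $L_l^J$ is then the tensor product of the $L_l^{\overline C}$, up to a shift of degree, and Lemma \ref{neutral}$(b)$ applies. For types (S), (K) and (Q), neutrality follows from Lemma \ref{neutral}$(a)$.

\subsection{Type (S)}
Claim (1) is Example \ref{takiff}. The simple $\g(A)$-module of lowest weight $(a_{il})$, with $\epsilon$ acting by zero, is a simple representation of $V_C$. So it is $L_l^C$, and (2) follows.

\subsection{Type (K)}
We first prove (2), allowing also $\dim P=2$. Write $u=c\otimes\phi$ with $c\in P$ and $\phi\in P^*$. Choose $e_0\in P$ and $f_0\in P^*$ with $\phi(e_0)=f_0(c)=1$ and $f_0(e_0)=0$. Let $S=\sum_kN_kV_C$ and $S_P=S\cap P$.

We construct a representation in which $\ft^*$, $S$ and $S^\perp\subset V_C^*$ act by zero. What remains of the local part is spanned by $\ft$, the Chevalley generators of $\g(A)$ (with $e_0,f_0$ at the odd vertex), and the spaces
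\[
Y^+=\ker\phi/S_P,\qquad Y^-=(S_P/\Bbbk c)^* .
\]
The conditions in (K) give $[Y^+,Y^-]=0$. They also show that $[f_0,Y^+]$ and $[e_0,Y^-]$ consist of combinations of the $p_j$ with $j$ a point, and these are central in $\g(A)$.

Grade $\g(A)=\g(A)_{-1}\oplus\g(A)_0\oplus\g(A)_1$ by the coefficient of $\delta$. Let $\mathcal O^\pm\simeq\Lambda(\g(A)_{\mp1}^*)$ be coinduced from the trivial module of $\g(A)_0\oplus\g(A)_{\pm1}$. The module $\mathcal O^+$ contains the invariant $1$. It also contains a vector $\xi^+$ of weight $\delta$, with $f_0\xi^+=1$, which is killed by the other negative generators. Define $\xi^-\in\mathcal O^-$ in the same way.

Let $\mathfrak a$ be the quotient of
\[
\g(A)\ltimes(\mathcal O^+\otimes Y^+\oplus\mathcal O^-\otimes Y^-)
\]
that identifies $1\otimes y$ with $[f_0,y]$ for $y\in Y^+$, and with $[e_0,y]$ for $y\in Y^-$. Sending $y$ to $\xi^\pm\otimes y$ realizes all the local relations in $\mathfrak a$. The algebra $\mathfrak a$ is finite-dimensional. Its even part is the semidirect product of $\g(A)_0$ and an ideal concentrated in non-zero degrees.

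Let $M$ be the simple $\g(A)_0$-module of lowest weight $\alpha_l$; it is finite-dimensional by hypothesis. Let $D$ be the top exterior power of the odd part of $\mathfrak a$ of negative degree. Induce $D^*\otimes M$ from $\mathfrak a_{\bar0}$ to $\mathfrak a$. The result is finite-dimensional, and its component of lowest degree is $M$. So $L_l^C$ is a subquotient of it, which proves (2).

Under the operators $N_k$ with $k\in C$, the space $P$ is the sum of a plane and a trivial module. Thus $V_C$ is a datum as in Example \ref{takiff} together with points to which (2) applies. Lemma \ref{neutral}$(b)$ now gives (1).

\subsection{Type (Q)}
Under $u$ the space $P$ is a sum of two planes. So $V_C$ is the datum of Example \ref{takiff} for $\mathfrak{sl}(2|2)$, which gives (1). Its positive roots are $\delta$, $\delta+\beta$, and the even roots $\beta=\alpha_b$ and $\gamma=2\delta+\beta$. Formula \eqref{gamma} holds, since it comes from Lemma \ref{basic}$(c)$.

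Let $e_\beta$, $e_\gamma$ be root vectors belonging to $\mathfrak{sl}_2$-triples. By neutrality, $N_\beta e_\beta$ and $N_\gamma e_\gamma$ act by zero on $L=L_l^C$, and the same holds for the opposite roots. By the PBW theorem it suffices to show that $e_\beta$ and $e_\gamma$ are locally nilpotent on $L$. As $L$ is simple, it is enough that each be nilpotent on one non-zero vector.

The vector $e_\beta^{m_l+1}v_l$ is killed by $V_C^*$, so it is zero. Put $r=\rk M_l$, and let $v'$ span $L_{\alpha_l+r\delta}=\Lambda^r(N_lP)$. This vector is killed by $\g_\delta$ and $\g_{-\gamma}$. These two spaces generate the negative part of the triangular decomposition obtained by the two odd reflections of $\mathfrak{sl}(2|2)$. By \eqref{gamma}, the $\gamma^\vee$-weight of $v'$ is $-n$, where $n=-\tr M_l-m_l-r\in\N_0$. Since $\gamma+\delta$ is not a root, $e_\gamma^{n+1}v'$ is also killed by $\g_\delta$ and $\g_{-\gamma}$. It therefore generates a proper submodule, so it is zero. This proves (2).

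\subsection{Type (H)}
Passive points do not act on $\overline C$, so (2) is clear. For (1), consider the Poisson superalgebra on odd variables $\xi_a,\eta_a$, $a=1,2,3$. Let $\G$ be the space of elements of degree $\le5$ modulo constants, with the form given by the Berezin integral.

Put $h_a=\xi_a\eta_a$. Then $\G$ is split, with $\ft$ spanned by the $h_a$ and $\ft^*$ by the $h_ah_b$. Let $\pm\varepsilon_a$ be the weights of $\xi_a$ and $\eta_a$. Up to a common scalar, $N_{\varepsilon_a}=\{h_bh_c,\cdot\}$, where $\{a,b,c\}=\{1,2,3\}$. The roots
\[
\delta=\varepsilon_3,\qquad \beta=\varepsilon_2-\varepsilon_3,\qquad \alpha=\varepsilon_1-\varepsilon_2-\varepsilon_3
\]
have spaces $\xi_3\Bbbk[h_1,h_2]$, $\xi_2\eta_3\Bbbk[h_1]$ and $\Bbbk\xi_1\eta_2\eta_3$, and no difference of them is a root. The triple $(N_\delta,N_\beta,N_\alpha)$ acts as multiplication by $(0,h_1,h_2-h_1)$ on the first space, and by $(h_1,-2h_1,0)$ on the second. This is the datum (H), so Lemma \ref{basic}$(a)$ gives (1).

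\subsection{Type (P)}
Let $l$ be passive. Let $x\in P$ act on $\Lambda(N_lP)$ by multiplication by $N_lx$, let $P^*$ act by contraction, and let $\ft^*$, the active points and their duals act by zero. Since $N_lN_k=0$ for all $k$, this is a simple representation of $V_{\overline C}$. This proves (2).

For (1), let $J_1,\dots,J_s$ be the components of the graph of active points. Let $P_a$ be $P$ with only the operators $N_j$, $j\in J_a$, retained, and let $P_0$ be $P$ with none retained. Put $S_a=\sum_{j\in J_a}N_jP\subset P_a$. The direct sum of the diagonal copy of $P$ and $\bigoplus_aS_a$ is a submodule of $P_0\oplus\dots\oplus P_s$. The map $(y,(y_a))\mapsto y+\sum y_a$ is a module map from it onto $P$. By Theorem \ref{lin}, we may therefore assume that $s=1$.

Write $E=c\otimes\phi$ and fix $w\in P$ with $\phi(w)=1$. Then $\phi(c)=0$, $N_jc=0$ and $N_jP\subset\ker\phi$. Moreover $N_j=\psi_j(\cdot)c$ on $\ker\phi$, with $\psi_k(N_jw)=b_{jk}$.

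Put $\h_1=\bigoplus_j\Bbbk h_j\oplus\ker\phi$. Define $\pi\colon\h_1\to\ker\phi$ by $\pi(h_j)=N_jw$ and by the identity on $\ker\phi$. Since $B=(b_{jk})$ is symmetric, $\h_1$ embeds in a space $\h_B$ with a non-degenerate symmetric form such that $\gamma_j=(h_j,\cdot)$ restricts to $\psi_j\pi$. Realize $\g(B)$ with Cartan subalgebra $\h_B$, simple roots $\gamma_j$ and simple root vectors $e_j$.

Give $\g(B)\otimes\Lambda(\xi,\eta)$ the form defined by the Berezin integral. Let $\G$ be its double extension \cite{BB} by the algebra $\mathfrak d$ spanned by $\partial_\xi$, $\partial_\eta$ and $Z=\xi\partial_\xi-\eta\partial_\eta$. That is,
\[
\G=\mathfrak d\ltimes\big(\g(B)\otimes\Lambda(\xi,\eta)\oplus\mathfrak d^*\big),
\]
where the central extension is given by $(y,z)\mapsto(d\mapsto(dy,z))$. This algebra is finite-dimensional and split, with $\ft=\h_B\oplus\Bbbk Z$.

Let $\delta=Z^*$ be the weight of $\xi$. It is central, and
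\[
\G_\delta=\Bbbk\partial_\eta\oplus\h_B\xi\oplus\Bbbk\partial_\xi^*,\qquad \G_{\gamma_j-\delta}=\Bbbk e_j\eta .
\]
Up to signs independent of $j$, the operator $N_{\gamma_j-\delta}=\ad(h_j\xi\eta)$ sends $\partial_\eta$ to $h_j\xi$ and $h\xi$ to $\gamma_j(h)\partial_\xi^*$. So the submodule $\Bbbk\partial_\eta\oplus\h_1\xi\oplus\Bbbk\partial^*_\xi$ maps onto $P$. No difference of the roots $\delta$, $\gamma_j-\delta$ is a root. Lemma \ref{basic}$(a)$ and Theorem \ref{lin} give (1). This completes the proof of Theorem \ref{suf}. \qed

\section{Classical thick vertices}
In this section we assume that all thick vertices are classical, and we prove Theorem \ref{main} in this case.

If $V$ is integrable, Proposition \ref{split} applies with $J=I_0$. The modules $L_j$ are the simple $\fs$-modules of Definition \ref{def:hat}, so $V'=\widehat V$. By Example \ref{takiff} and Theorem \ref{lin},
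\[
H_V=H_{\widehat V}\prod_{\alpha\in\Delta^+(\fs)}(1-e^\alpha)^{-2},
\]
where $\widehat V$ is graded by the weights of the $L_j$. This gives the formula for $\GK\B(V)$. Together with Theorems \ref{diag}, \ref{lin} and \ref{suf}, it proves that $(i)$--$(iii)$ are sufficient.

Conversely, assume that $\GK\B(V)<\infty$. Every Lie cell has a matrix of finite type, by Step 1 in the proof of Theorem \ref{nec}. Suppose that a Jordan block acts on a vertex $k$. Apply Lemma \ref{real}$(c)$ to the weak datum formed by these two vertices. It shows that $k$ acts on the block, so they lie in the same cell. Together with Theorem \ref{small}$(a)$, this shows that $V$ is integrable. So $\GK\B(\widehat V)<\infty$. Note that every cell of $\widehat V$ contains an odd vertex.

We claim that a point $l$ of $\widehat V$ that acts on a thick vertex is classical. Choose a shortest path $l,i_0,\dots,i_r$ in which each vertex acts on the next and $i_r$ is thick and odd. Then $i_0,\dots,i_{r-1}$ are Jordan blocks. If $r=0$, then $q_{ll}=\pm1$ by Theorem \ref{small}.

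If $r\ge1$, restrict to the path, and replace $V_{i_r}$ by an invariant plane on which $i_{r-1}$ acts. Apply Lemma \ref{neutral}$(a)$ and Proposition \ref{split} with $J=\{i_0,\dots,i_r\}$. By Lemma \ref{basic}$(b)$, $L_l$ has the weights $\alpha_l$ and $\alpha_l+\alpha_{i_0}+\dots+\alpha_{i_a}$, $0\le a\le r$. We get three vertices labelled $\pm q_{ll}$, pairwise joined by $q_{ll}^2$. So $q_{ll}=\pm1$ by (D2).

In both cases the path is a weak datum. In the diagram of Lemma \ref{ext}, the vertices of degrees $\alpha_l$ and $\alpha_l+\alpha_{i_0}+\dots+\alpha_{i_r}$ have opposite labels and the same neighbours. By (D1) they have no neighbours. This proves the claim.

Hence every connected component of $\widehat V$ is either of diagonal type, or weak without Lie cells. Theorems \ref{diag}, \ref{lin} and \ref{nec} give $(iii)$. \qed

\section{The exceptional data}

\subsection{Finite GK-dimension}\label{ss:exc}
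The reflection $R_x$ exchanges $\mathfrak E_\star$ with $\mathfrak C_1$, $\X_2$ with $\X_4$, and $\X_3$ with $\mathfrak C_2$. It fixes the other two rows of Table \ref{tab}. Also, $\mathfrak E_\star$ is contained in $\X_2$. By Lemma \ref{refl}, it suffices to treat the four data with $(a_{ii},a_{ix},a_{ik})=(0,a,1)$, $a\in\{0,-1\}$.

For $r\in\Bbbk^\times$ put $X=\left(\begin{smallmatrix}1&1\\0&r^2\end{smallmatrix}\right)$. Let $g_i$, $g_x$, $g_k$ act on $V_i$ by
\[
-1,\qquad r^{-1}(r^{-2}X)^a,\qquad X,
\]
and let $g_i$ act trivially on the two points. Put $q_{xx}=r$ if $a=0$, and $q_{xx}=-1$ if $a=-1$. Put $(q_{kk},\tq_{xk})=(r^{-2},1)$ or $(-1,r^{-1})$. At $r=-1$ these four families give the four data.

If $r$ is not a root of unity, $X$ has eigenvectors $v_+$, $v_-$ with eigenvalues $1$, $r^2$, and the braiding is diagonal. Its diagram has labels $\pm r^{(\alpha,\alpha)/2}$, the sign being the parity of $\alpha$, and edges $r^{(\alpha,\alpha')}$, for the following systems of simple roots of $\mathfrak{osp}(4|4)$:
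\[
\begin{array}{c|cccc}
 & v_+ & x & v_- & k\\ \hline
\mathfrak E_{\star,\infty} & \eta_1-\varepsilon_1 & \varepsilon_1-\varepsilon_2 & \varepsilon_2-\eta_2 & 2\eta_2\\
\X_2 & \varepsilon_1-\eta_1 & \eta_1-\varepsilon_2 & \varepsilon_2-\eta_2 & 2\eta_2\\
\X_1 & \varepsilon_1-\eta_1 & \eta_1-\eta_2 & \eta_2-\varepsilon_2 & \eta_2+\varepsilon_2\\
\X_3 & \eta_1-\varepsilon_1 & \varepsilon_1-\eta_2 & \eta_2-\varepsilon_2 & \eta_2+\varepsilon_2
\end{array}
\]
Here the $\varepsilon_a,\eta_a$ are orthogonal, and $(\varepsilon_a,\varepsilon_a)=-(\eta_a,\eta_a)$ equals $1$ in the first two rows and $-1$ in the last two.

For all such $r$ the root system is that of $\mathfrak{osp}(4|4)$ \cite{H}. So the Hilbert series does not depend on $r$, and the GK-dimension is 6, the number of even positive roots. These values of $r$ are Zariski dense. By semicontinuity, $\GK\B(V)\le6$ at $r=-1$.

\subsection{There are no others}
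Assume that $V$ is connected, that $\GK\B(V)<\infty$, and that some thick vertex $i$ is not classical. By Theorem \ref{small}, $\tq_{ix}\ne1$ for some $x$. We use the diagrams $\D(J)$ of Lemma \ref{ext}, including $\D(\varnothing)$.

\step1 \emph{The vertex $x$ is a point, $q_{ii}=q_{xx}=\tq_{ix}=-1$, and $x$ is the only vertex with $\tq_{ix}\neq1$.} By (D1), $q_{ii}=-1$. By (D3), $x$ is a point. If $i$ is a block or $x$ acts on $i$, Theorem \ref{small} gives the labels. Otherwise choose $j$ acting on $i$.

Suppose that $\tq_{ij}=1$. Then $q_{jj}=\pm1$, and $\D(\{i,j\})$ has vertices of degrees $\alpha_j$ and $\alpha_i+\alpha_j$ with opposite labels. The one labelled 1 is isolated, so the other is joined to $x$ by $\tq_{ix}^{\pm1}$. Apply (D4) to this vertex and two vertices of degree $\alpha_i$.

Suppose that $\tq_{ij}\ne1$. Then $j$ is a point labelled $-1$, and $\tq_{jx}\ne1$ by (D3). Reflect $V_{\{i,j,x\}}$ at $j$. We obtain a block of degree $\alpha_i'$ with $\cp{\alpha_x'}{{\alpha_i'}}=2$, against Theorem \ref{small}$(a)$.

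If $y\neq x$ also satisfied $\tq_{iy}\ne1$, then (D2) would give $\tq_{xy}=1$, and we would get an induced square.

\step2 \emph{The point $x$ is linked to no other thick vertex $m$.} By Step 1, $\tq_{im}=1$. If $\tq_{xm}\ne1$, then $x$ has four pairwise non-adjacent neighbours. If $\tq_{xm}=1$ and $x$ acts on $m$, consider $\D(\{x,m\})$. The vertices of degrees $\alpha_x$ and $\alpha_x+\alpha_m$ form an induced square with two vertices of degree $\alpha_i$. Both cases contradict (D3). In particular, $R_xV$ is defined.

\step3 \emph{If $k\ne x$ is linked to $i$, then $I=\{i,x,k\}$, $\dim V_i=2$ and $k$ is a point.} We have $\tq_{ik}=1$ and $q_{kk}=\pm1$. In $\D(\{i,k\})$ the degrees $\alpha_k$ and $\alpha_i+\alpha_k$ both occur, with opposite labels. By (D1), $\tq_{xk}=q_{kk}$ and $\tq_{ky}=1$ for $y\ne x$, and the vertices labelled $-1$ are adjacent to $x$.

If $k$ were thick, both degrees would have multiplicity $\ge2$, by Lemma \ref{basic}$(b)$. So (D3) shows that $k$ is a point and $\dim V_i=2$. Now $x$ has three pairwise non-adjacent neighbours. Any further vertex linked to $i$, $x$ or $k$ produces a fourth:
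\begin{itemize}
\item if $k'$ is linked to $i$, take one of $\alpha_{k'}$, $\alpha_i+\alpha_{k'}$ in $\D(\{i,k,k'\})$;
\item if $y$ is linked to $x$ and not to $i$, take $y$ itself;
\item otherwise $k$ acts on a thick vertex $m$; take one of $\alpha_k+\alpha_m$, $\alpha_i+\alpha_k+\alpha_m$ in $\D(\{i,k,m\})$.
\end{itemize}
The degrees used here are roots by Lemma \ref{basic}$(b)$.

\step4 \emph{In the situation of Step 3, $V$ is exceptional.} We have $a_{ik}\neq0$. Suppose first that $a_{ii}\ne0$. Then $a_{ix}=-a_{ii}$ by Theorem \ref{small}$(a)$, and $\cp{\alpha_k}{\alpha_i}=-2n$ with $n\ge1$ by Lemma \ref{real}. The roots $\alpha_k+a\alpha_i$, $0\le a\le2n$, have labels $(-1)^aq_{kk}$, and those labelled $-1$ are adjacent to $x$. By (D3) there is only one of these. So $n=1$ and $q_{kk}=1$, and $V$ is $\X_4$.

If $a_{ii}=a_{ix}=0$, then $V$ is $\mathfrak E_{\star,\infty}$ or $\X_1$.

Finally, suppose that $a_{ii}=0\ne a_{ix}$. The parameters of $R_xV$ are $(a_{ix},-a_{ix},a_{ik})$ if $q_{kk}=1$, and $(a_{ix},-a_{ix},a_{ik}+a_{ix})$ if $q_{kk}=-1$. The label of $k$ does not change. By the first case, $R_xV$ is $\X_4$ when $q_{kk}=1$, and its third parameter vanishes when $q_{kk}=-1$. Either way $a_{ik}=-a_{ix}$, so $V$ is $\X_2$ or $\X_3$.

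\step5 \emph{If only $x$ is linked to $i$, then $V$ is exceptional.} Here $x$ acts on $i$. So $i$ is a block in $V$ or in $R_xV$, and $\dim V_i=2$. If $I=\{i,x\}$, then $V$ is $\mathfrak E_\star$ or $\mathfrak C_1$, by Theorem \ref{small}.

Otherwise some point $y$ satisfies $\tq_{xy}\ne1$. In the connected datum $R_xV$, the vertex $y$ acts on $i$. So $R_xV$ is exceptional by Steps 3 and 4. Since Table \ref{tab} is stable under $R_x$, the datum $V$ is exceptional too.

This completes the proof of Theorem \ref{main}. \qed

\end{document}
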